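# On the signs of exponential sums to composite moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** For squarefree $q$, let $V(q)$ be a hyper-Kloosterman sum modulo $q$, or the complete exponential sum of a polynomial of odd degree that permutes only finitely many prime fields. Put $\varepsilon(q):=V(q)/|V(q)|$. We show that $\sum_{n\le Q}\big|\sum_{m\le Q}\varepsilon(mn)\big|=o(Q^2)$. When the local sums are real, each sign is taken on a set of moduli of positive lower density, and infinitely often at moduli with at most three prime factors. No automorphic forms are used.

**Keywords:** hyper-Kloosterman sums, twisted multiplicativity, sign changes, multiplication table.

**2020 Mathematics Subject Classification:** 11L05, 11L07, 11N36, 11N37.

## 1. Introduction

For $q\ge1$, $k\ge2$ and $f\in\mathbb Z[T]$, put $\mathrm e(u):=e^{2\pi iu}$ and
$$\mathrm{Kl}_k(q):=q^{(1-k)/2}\!\!\sum_{x_1\cdots x_k\equiv1\ (q)}\!\!\mathrm e\Big(\frac{x_1+\dots+x_k}q\Big),\qquad W_f(q):=q^{-1/2}\sum_{x\bmod q}\mathrm e\Big(\frac{f(x)}q\Big).$$
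These sums are real when $k$ is even and when $f$ is odd, respectively. Their oscillation as the modulus varies is the subject of the Linnik–Selberg conjecture, of Katz's questions on prime moduli [13], and of Patterson's conjectures [20].

Kuznetsov [16] obtained cancellation in $\sum_{q\le X}\mathrm{Kl}_2(q)$. Fouvry and Michel [6] proved that $\mathrm{Kl}_2(q)$ takes each sign for $\gg X/\log X$ squarefree $q\le X$ with at most 23 prime factors. Xi [22] reached seven prime factors, and values down to two have been announced [23]. These results depend on spectral theory, as do those of Livné and Patterson [17] for cubic $f$ and of Buttcane [1] for $k=3$.

No such tool is available for $k\ge4$, or for a polynomial such as $T^5+T$. The general estimates of [11], [5] and [15] concern absolute values, so they do not detect signs. We know of no earlier proof that $\mathrm{Kl}_4(q)$ or $W_{T^5+T}(q)$ changes sign infinitely often on squarefree $q$.

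Our aim is to obtain oscillation from the Chinese remainder theorem and information at individual primes. Given functions $g_p:\mathbb F_p^\times\to\mathbb C$, put
$$V(q):=\prod_{p\mid q}g_p\big((q/p)^{-1}\big)\tag{1·1}$$
for squarefree $q$. Let $\varepsilon(q):=V(q)/|V(q)|$, with $\varepsilon(q):=0$ if $q$ is not squarefree or $V(q)=0$.

Write $\chi_p$ for the Legendre symbol. We call $V$ *admissible* if $g_p(-x)=\overline{g_p(x)}$, if each $g_p$ vanishes everywhere or nowhere, and if, as $p\to\infty$,
$$\max_x|g_p(x)|\ll1,\qquad\sum_x|g_p(x)|^2\gg p,\qquad\max_{j\in\{0,1\},\,h}\Big|\sum_xg_p(x)\chi_p(x)^j\,\mathrm e\Big(\frac{hx}p\Big)\Big|=o(p).\tag{1·2}$$
We call $V$ *real* if all the $g_p$ are real.

We check below that every $\mathrm{Kl}_k$ is admissible. So is $W_f$, when $f$ has odd degree and permutes $\mathbb F_p$ for only finitely many $p$. By Fried's theorem [7], the last condition excludes only compositions of linear, cyclic and Dickson polynomials. In particular $T^5+T$ is allowed.

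**Theorem 1.1.** *If $V$ is admissible, then*
$$\sum_{n\le Q}\Big|\sum_{m\le Q}\varepsilon(mn)\Big|=o(Q^2)\qquad(Q\to\infty).$$
*In particular, if $V$ is real, each sign has limiting frequency $\frac12$ among the pairs $m,n\le Q$ with $\varepsilon(mn)\ne0$.*

The products $mn$ occurring here form a set of density zero. The next result reaches a positive proportion of all moduli.

**Theorem 1.2.** *If $V$ is admissible and real, then for each sign and all large $X$,*
$$\#\{q\le X:\ \varepsilon(q)=\pm1\}\gg_V X.$$

**Theorem 1.3.** *If $V$ is admissible and real, and $X$ is large, then each sign is taken at $\gg_V X/(\log X)^4$ squarefree moduli $q\le X$ with at most three prime factors.*

*Remark.* Both values of $j$ are needed in (1·2). Theorem 1.1 fails for $g_p=1$, and it also fails for quadratic Gauss sums. We do not prove that each sign occupies half of all squarefree moduli, and the method says nothing about prime moduli.

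## 2. Proofs

We first verify the examples. Formula (1·1) and the symmetry of $g_p$ are immediate in both cases.

For $\mathrm{Kl}_k$, the function $g_p$ is, up to sign, the normalized trace function of the pull-back of the Kloosterman sheaf by $x\mapsto x^k$. The unnormalized sum is congruent to $\pm1$ modulo $1-\mathrm e(1/p)$, so it never vanishes. For $p>2$, the Kloosterman sheaf has the connected geometric monodromy group $\mathrm{SL}_k$ or $\mathrm{Sp}_k$ [14, Theorem 11.1]. The pull-back is therefore geometrically irreducible, of rank $k\ge2$ and bounded conductor. Deligne's theorem [3] gives $|g_p|\le k$ and $\sum|g_p|^2=p+O_k(\sqrt p)$. It also bounds the last sum in (1·2) by $O_k(\sqrt p)$.

For $W_f$, let $N(h)$ be the number of solutions of $f(y)=h$ in $\mathbb F_p$. The sum $g_p(x)=p^{-1/2}\sum_hN(h)\mathrm e(xh/p)$ vanishes exactly when $N$ is constant, that is, when $f$ permutes $\mathbb F_p$. The last sum in (1·2) has modulus $\sqrt p\,|N(-h)-1|$ or $|\sum_y\chi_p(f(y)+h)|$. Weil's bounds thus give the first and third conditions. Finally, a polynomial that does not permute $\mathbb F_p$ omits at least $(p-1)/\deg f$ values [21]. Hence $\sum|g_p|^2=\sum_h(N(h)-1)^2\gg p$.

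Now let $V$ be admissible. Put $\varepsilon_p(x):=g_p(x^{-1})/|g_p(x^{-1})|$, with value $0$ if $p\mid x$ or $g_p=0$, and set
$$\varepsilon_m(x):=\prod_{p\mid m}\varepsilon_p(xm/p).$$
Then $\varepsilon_m$ has period $m$ and $\varepsilon_m(-x)=\overline{\varepsilon_m(x)}$. For all positive integers $l,m,n$,
$$\varepsilon(lmn)=\varepsilon_l(mn)\,\varepsilon_m(ln)\,\varepsilon_n(lm),\tag{2·1}$$
both sides being zero if $lmn$ is not squarefree.

The cancellation in Theorem 1.1 comes from the following mean square bound for truncated divisor sums. The idea of combining such a bound with the sparseness of the support goes back to Hooley [10].

**Lemma 2.1.** *Fix coprime integers $r,r'\ge1$ and a set $\Omega\subset(0,1]^2$ defined by finitely many linear inequalities. Fix functions $E,H:\mathbb Z^2\to\mathbb C$, periodic modulo $r$ and $r'$ respectively. Assume that $E(x,y)=0$ when $(xy,r)>1$, and that*
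$$\sum_{\substack{x,y\bmod r\\ xy\equiv w}}E(x,y)=0\qquad\big((w,r)=1\big).$$
*Put $U(w):=\sum_{xy=w,\ (x,y)\in Q\Omega}E(x,y)H(x,y)$. Then, as $Q\to\infty$,*
$$\sum_w|U(w)|^2\ll Q^2,\qquad\sum_w|U(w)|=o(Q^2).$$

*Proof.* Write $G:=EH$. The solutions of $xy=x'y'$ are uniquely of the form $(x,y,x',y')=(ac,bd,ad,bc)$ with $(a,b)=1$. By Möbius inversion,
$$\sum_w|U(w)|^2=\sum_{j\le Q}\mu(j)\sum_{\substack{a,b,c,d\ge1\\(ac,bd),\,(ad,bc)\in(Q/j)\Omega}}G(jac,jbd)\,\overline{G(jad,jbc)}.$$

The summand is periodic modulo $rr'$, and we claim that its mean is zero. It vanishes if $(j,r)>1$. Otherwise the parametrization is a surjective homomorphism from quadruples of units modulo $r$ to the unit solutions of $xy\equiv x'y'$. The complete sum modulo $r$ of the factors $E$ is then a multiple of $\sum_w|\sum_{xy\equiv w}E(x,y)|^2=0$. The claim follows from the Chinese remainder theorem.

Put $Z:=Q/j$, and split the inner sum into ranges $A\le\max(a,b)<2A$, where $1\le A\le Z$ is a power of $2$. Each range is a semialgebraic set of bounded complexity inside $[0,2A]^2\times[0,Z/A]^2$. By Davenport's lemma [2], its number of points in a class modulo $rr'$ is its volume divided by $(rr')^4$, with an error bounded in terms of its coordinate projections. Here that error is $O(AZ+Z^2/A)$.

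The main terms cancel. Summing the errors over $A$ and $j$ gives the first bound. The second follows by Cauchy's inequality, since only $o(Q^2)$ integers are products of two integers up to $Q$ [4]. ∎

**Lemma 2.2.** *There is $\eta>0$ with the following property. For every large prime $p$ and every $\lambda\in\mathbb F_p^\times$, the function*
$$\Phi_p(w):=\frac1{p-1}\sum_{xy=w}\varepsilon_p\big(\lambda x(x-y)\big)\,\overline{\varepsilon_p\big(\lambda y(x-y)\big)}\qquad(w\in\mathbb F_p^\times)$$
*has mean square at most $(1-\eta)^2$.*

*Proof.* Write $\chi=\chi_p$ and $\gamma_j:=\chi^jg_p/|g_p|$ for $j=0,1$, with $\gamma_j(0)=0$. Inner products and Fourier coefficients refer to the uniform probability on $\mathbb F_p$.

Let $h:=1/(\lambda w)$. Terms with $x=y$ vanish. In the other terms, the inverses of the two arguments are $\xi:=1/(\lambda(x^2-w))$ and $\xi+h$. Each $\xi\ne0,-h$ arises from $1+\chi(w\xi(\xi+h))$ values of $x$. Thus
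$$\Phi_p(w)=\frac p{p-1}\big(C_0(h)+\chi(\lambda h)C_1(h)\big),\qquad C_j(h):=\sum_\nu|\widehat{\gamma_j}(\nu)|^2\,\mathrm e(-\nu h/p).$$

Arrange the $2p$ numbers $|\widehat{\gamma_j}(\nu)|^2$ as $v_1\ge v_2\ge\cdots$. Their sum is at most $2$. By Parseval's identity, and the evaluation of Gauss sums for the cross term, the mean square of $\Phi_p$ is at most $\sum v_i^2+O(p^{-1/2})$.

Distinct functions $\chi(\xi)^j\mathrm e(\nu\xi/p)$ have inner product $O(p^{-1/2})$. Hence $v_1+\dots+v_I\le1+O(Ip^{-1/2})$. Taking $I=\lfloor p^{1/4}\rfloor$, we get
$$\sum_iv_i^2\le v_1(v_1+\dots+v_I)+2v_I\le v_1+O(p^{-1/4}).$$

Some unimodular multiple $\phi$ of one of these functions satisfies $\|\gamma_0-\phi\|^2\le2-2\sqrt{v_1}$. By (1·2),
$$1\ll\langle g_p,\gamma_0\rangle\le|\langle g_p,\phi\rangle|+\|g_p\|\,\|\gamma_0-\phi\|\ll o(1)+(1-\sqrt{v_1})^{1/2}.$$
So $v_1$ is bounded away from $1$. ∎

**Proof of Theorem 1.1.** We remove one factor of the modulus by Cauchy's inequality and pass to the complementary divisor. We recall a step of this kind from the work [19] on Ostmann's problem.

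Fix $0<\theta<1$ and a squarefree $r$ whose prime factors are large. Put
$$S_r:=\sum_{n\le Q/r}\Big|\sum_{m\le Q}\varepsilon(rmn)\Big|.$$
In (2·1), the factor $\varepsilon_n(rm)$ depends only on $m\bmod n$. Cauchy's inequality over the pairs $(n,\,m\bmod n)$ gives $S_r\le\theta Q^2/r+(Q/r)\Sigma^{1/2}$, where
$$\Sigma:=\sum_{\theta Q/r<n\le Q/r}\ \sum_{\substack{x,y\le Q\\x\equiv y\ (n)}}\varepsilon_r(xn)\overline{\varepsilon_r(yn)}\ \varepsilon_x(rn)\overline{\varepsilon_y(rn)}.$$
Write $x-y=tn$, so that $|t|\le r/\theta$. Each $t$ contributes at most $Q^2/r$ in modulus, and opposite values of $t$ give conjugate contributions. We use this trivial bound when $t=0$ or $(t,r)>1$.

Suppose that $t\ge1$ and $(t,r)=1$. Let $p\nmid t$. If $p\mid x$, then $n\equiv-t^{-1}y\pmod p$. If $p\mid y$, then $n\equiv t^{-1}x\pmod p$. In either case, $p$ contributes to $\varepsilon_x(rn)\overline{\varepsilon_y(rn)}$ the factor
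$$\overline{\varepsilon_p(rt^{-1}xy/p)}.$$
This remains true if $p$ divides both $x$ and $y$, since then $p\mid n$ and the factor is zero. The primes $p\nmid t$ therefore contribute a function $\Psi(xy)$ of the product alone, with $|\Psi|\le1$.

The primes dividing $t$, together with the condition $t\mid x-y$, contribute a function $H(x,y)$ of period $t^2$, with $|H|\le1$.

It remains to treat the factor at $r$. Let $\Phi:=\prod_{p\mid r}\Phi_p$, where $\Phi_p$ is formed with $\lambda=t^{-1}r/p$ and $\Phi_p(0):=0$. Then
$$\varepsilon_r(xn)\overline{\varepsilon_r(yn)}=\Phi(xy)+E(x,y),$$
and $E$ satisfies the hypotheses of Lemma 2.1. The part involving $E$ is $\sum_w\Psi(w)U(w)=o(Q^2)$. As $y\le Q$ and $n\le Q/r$ vary, the pair $(y+tn,y)$ is equidistributed modulo $r$. By Lemma 2.2, the part involving $\Phi$ is at most $\{(1-\eta)^{\omega(r)}+o(1)\}Q^2/r$ in modulus. Altogether,
$$\frac\Sigma{Q^2}\le\frac1r+\frac2\theta\Big(\sum_{p\mid r}\frac1p+(1-\eta)^{\omega(r)}\Big)+o(1).\tag{2·2}$$

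Choose $J\ge2$ with $(1-\eta)^J\le\theta^3$. Choose disjoint finite sets $\mathcal P_1,\dots,\mathcal P_J$ of large primes, all exceeding $J/\theta^3$, such that $L_j:=\sum_{p\in\mathcal P_j}1/p\ge J^3/\theta$. If $r$ is a product of one prime from each set, then (2·2) gives $S_r\le4\theta Q^2/r$ for large $Q$.

By Chebyshev's inequality, all but $(\theta+o(1))Q$ integers $n\le Q$ have at least $(1-1/J)L_j$ prime factors in $\mathcal P_j$ for every $j$. Each such $n$ is divisible by at least $\frac14\prod L_j$ of the products $r$. Since $\sum_r1/r=\prod L_j$, the sum in the theorem is at most $(17\theta+o(1))Q^2$. As $\theta$ is arbitrary, the proof is complete. ∎

From now on $V$ is real, so every $\varepsilon_m$ is even. By (1·2), $g_p$ takes both signs for all large $p$. Fix such a prime $\ell\equiv11\pmod{12}$. Since $-1$ is not a square modulo $\ell$, the function $\varepsilon_\ell$ takes both signs on each coset of the squares.

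For Theorem 1.2 we construct quadruples of moduli whose signs have product $-1$. Consider integers $a,b,c,d,m,n,s\ge1$ and $t\ne0$ with
$$a-b=st,\qquad ac-bd=tn,\qquad ad-bc=tm.\tag{2·3}$$
Put
$$y_1:=acn,\quad y_2:=bdn,\quad y_3:=adm,\quad y_4:=bcm,\qquad\Pi:=abcdmn.$$
Then $1/y_1-1/y_2=1/y_3-1/y_4$. This is Cayley's cubic surface, and the factorization of the $y_i$ is a special case of the one used by Heath-Brown [9].

From (2·3) we obtain
$$an+bm=s(a+b)c,\qquad bn+am=s(a+b)d,\tag{2·4}$$
$$t(cn-dm)=a(c^2-d^2),\qquad t(dn-cm)=b(c^2-d^2).\tag{2·5}$$
Suppose that $\ell\Pi$ is squarefree and that $g_p\ne0$ for all $p\mid\Pi$. Then $(t,ab)=1$. Each of the six factors of $\Pi$ occurs in exactly two of the $y_i$. By (2·3)–(2·5), its two cofactors are congruent up to sign modulo that factor. So (2·1) gives
$$\prod_{i\le4}\varepsilon(\ell y_i)=\prod_{i\le4}\varepsilon_\ell(y_i).\tag{2·6}$$

We must show that such quadruples are spread over a positive proportion of the integers. We use first and second moments with a restriction on the number of prime factors, in the manner of Maier and Tenenbaum [18]. Let
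$$L:=\log X,\qquad Y:=X^{1/100},\qquad z:=Y^\delta,$$
where $\delta>0$ is a small absolute constant. Let $\omega_z(N)$ count the primes $p\le z$ dividing $N$, and put $\varrho(N):=3^{-\omega_z(N)}$.

**Lemma 2.3.** *Let $\mathcal B\subset\mathbb Z^i$, $i\le5$, be a box with all sides at least $Y^{1/2}$. For $p\le z$, let $\phi_p:\mathbb F_p^i\to[0,1]$ equal $1$ outside a set of density at most $\min(\frac12,100/p)$. If $\delta$ is small enough and $X$ is large, then*
$$\frac12\prod_{p\le z}\mathbb E\phi_p\le\frac1{|\mathcal B|}\sum_{x\in\mathcal B}\prod_{p\le z}\phi_p(x)\le2\prod_{p\le z}\mathbb E\phi_p.$$

*Proof.* Suppose first that the $\phi_p$ take only the values $0$ and $1$. This is a sieve problem of bounded dimension, with remainder $O(|\mathcal B|qY^{-1/2})$ at modulus $q$. The fundamental lemma [12, Lemma 6.3], at level $Y^{1/5}$, gives the expected main term with relative error $O(e^{-1/(5\delta)})$. The remainders total $O(|\mathcal B|Y^{-1/10})$, which is negligible.

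In general, apply this case to the indicators of $\phi_p(x)\ge u_p$, and integrate each $u_p$ over $(0,1)$. ∎

After an affine change of variables, the lemma also applies within a residue class, provided the primes dividing its modulus are omitted. In upper bounds we may also omit the primes below $200$.

Call a list of positive numbers *comparable* if all their ratios are at most $1000$. Let $\mathcal R$ be the set of solutions of (2·3) satisfying the following conditions.

1. We have $Y^9\le a,b\le Y^{10}$, $Y\le|t|\le Y^2$, and $X/1000\le y_i\le X$ for all $i$.
2. The numbers $a,b,s|t|$ are comparable, and so are $ac,bd,ad,bc,|t|m,|t|n$.
3. Both $\Pi$ and $t$ are squarefree.
4. We have $\prod_{p\mid\Pi,\,p\le z}p\le Y$ and $\omega_z(\Pi)\ge1.9\log L$.

Let $\mathcal R^-$ be the subset on which $\prod_i\varepsilon(\ell y_i)=-1$.

**Lemma 2.4.** *We have $\sum_{\mathcal R^-}\varrho(\Pi)\gg XL^{-2}$.*

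*Proof.* We take $b,d,s,t,u$ as free variables and solve (2·3) by
$$a=b+st,\qquad c=d+tu,\qquad m=sd-bu,\qquad n=sd+au.$$
Let $A\in[Y^9,Y^{10}/3]$ and $T\in[Y,Y^2/2]$ be powers of $2$, and put $D:=\sqrt{XT}/(10A)$. Consider the box
$$b/A,\ \ d/D,\ \ t/T,\ \ sT/A\in[1,1.1],\qquad uT/D\in[0.1,0.2].$$
It has $\asymp X$ points, all satisfying conditions 1 and 2. There are $\asymp L^2$ such boxes, and they are disjoint.

Let $p_0$ be a large constant, exceeding $\ell$ and every prime with $g_p=0$. We restrict the variables to one residue class modulo $\prod_{p\le p_0}p^2$, chosen as follows.

For $p\ne\ell$, take $b\equiv d\equiv s\equiv1$, $u\equiv0$ and $t\equiv p\pmod{p^2}$. Then $p\nmid\Pi$ and $p^2\nmid t$.

Modulo $\ell$, choose $\alpha$ with $\varepsilon_\ell(\alpha^2)=-\varepsilon_\ell(1)$, and take
$$t\equiv-\alpha^2-1,\qquad b\equiv c\equiv1,\qquad a\equiv-d\equiv\alpha.$$
Here $t$ is a unit, so $s$ and $u$ are determined. We find $\ell\nmid\Pi$, $y_1\equiv-y_2$, $y_3\equiv-\alpha^2$ and $y_4\equiv1$. By (2·6), every point of $\mathcal R$ in our class lies in $\mathcal R^-$.

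Modulo a prime $p>p_0$, each factor of $\Pi$ vanishes with density $1/p+O(p^{-2})$, and any two vanish together with density $O(p^{-2})$. By Lemma 2.3, the total weight $\varrho(\Pi)$ of our class in one box is $\asymp XL^{-4}$. Normalize this weight to a probability. It suffices to show that conditions 3 and 4 hold with probability at least $\frac12$.

For $p_0<p\le z$, split into classes modulo $p^2$ and apply Lemma 2.3. The probability that $p\mid\Pi$ is $O(1/p)$, and the probability that $p^2$ divides $\Pi$ or $t$ is $O(p^{-2})$, with absolute constants. So these primes violate condition 3 with probability $O(1/p_0)$. By Markov's inequality, the first part of condition 4 fails with probability $O(\delta)$.

Next apply Lemma 2.3 with $0.95/3$ in place of $1/3$. It shows that $0.95^{\omega_z(\Pi)}$ has mean $\ll L^{-0.1}$. Hence the second part of condition 4 fails with probability $\ll L^{-0.1-1.9\log0.95}=o(1)$.

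For primes $p>z$ we count without weights. Discard the points at which some such $p$ divides $(b,st)$ or $(s,u)$, or $p^2$ divides one of $a,b,t$. Their proportion is $O(1/z)$. At the remaining points, $p\mid s$ implies $p\nmid mn$.

Now fix $b,s,t,u$ and vary $d$. Divisibility of any one of $c,d,m,n$ by $p^i$ confines $d$ to at most one class modulo $p^i$. If $p^2\mid\Pi$, there are two possibilities. Either $p^2$ divides one of these four numbers, and then $p\le X^{1/4}$. Or $p$ divides one of them and also divides $abstu(a+b)$, which has $O(1)$ prime factors above $z$. The proportion lost is $\ll1/z+X^{1/4}/D=o(L^{-4})$.

Taking $p_0$ large and $\delta$ small completes the proof. ∎

Let $\nu(y)$ be the sum of $\varrho(\Pi)$ over the elements of $\mathcal R$ with $y_1=y$.

**Lemma 2.5.** *We have $M:=\sum_y\nu(y)^2\ll XL^{-4}$.*

*Proof.* Write $c=c_0P$ and $n=n_0R$, where $c_0,n_0$ contain exactly the prime factors up to $z$. Put $K:=ac_0n_0\le Y^{11}$, so that $y_1=KPR$. By (2·3) and (2·4),
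$$bd=\Lambda_1:=ac_0P-tn_0R,\qquad bm=\Lambda_2:=s(2a-st)c_0P-an_0R,\tag{2·7}$$
where $b=a-st$. Thus an element of $\mathcal R$ is determined by $a,c_0,n_0,s,t,P,R$.

A given $y\le X$ admits only $O(1)$ pairs $(P,R)$. By Cauchy's inequality, $M\ll\sum\varrho(\Pi)\varrho(\Pi')$, summed over pairs of elements of $\mathcal R$ with the same $K,P,R$. Dashes refer to the second element.

Since $1.9\log3>2$, condition 4 gives $\varrho(\Pi)\le L^{-2}$. So the pairs of equal elements contribute at most
$$L^{-2}\sum_y\nu(y)\le L^{-2}(XM)^{1/2}.$$
It is therefore enough to bound the contribution of distinct elements by $O(XL^{-4})$.

Fix $K$, its factorizations $ac_0n_0=a'c_0'n_0'$, and dyadic ranges $|t|\asymp T$, $|t'|\asymp T'$. Conditions 1 and 2 give
$$P\asymp n_0\sqrt{XT}/K,\qquad R\asymp\sqrt{X/T}/n_0.\tag{2·8}$$
In particular $Tn_0^2\asymp T'n_0'^2$, which leaves $O(L)$ pairs $(T,T')$. Put $\psi(N):=\prod_{p\mid N}(1+1/p)$. We shall prove that the sum over the remaining variables satisfies
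$$\sum\varrho(bdm)\,\varrho(b'd'm')\ll\frac{X\psi(K)^C}{KL^6},\tag{2·9}$$
with $C$ absolute. This suffices, because there are at most $9^{\omega(K)}$ pairs of factorizations, $9^{\omega(K)}\varrho(K)^2\ll1$, and $\sum_{K\le Y^{11}}\psi(K)^C/K\ll L$.

We have $s\asymp S:=a/T$ and $s'\asymp S':=a'/T'$, with $S,S'\gg Y^7$. So $(s,t,s',t')$ lies in a box with $\asymp aa'$ points. Fix such a quadruple and put $v:=(b,b')$.

By condition 3, $bb'$ is coprime to $KPR$. The congruences $b\mid\Lambda_1$ and $b'\mid\Lambda_1'$ therefore force
$$v\mid\Delta_1:=n_0^2t-n_0'^2t'.\tag{2·10}$$
They also determine $P$ modulo $[b,b']\le Y^{20}$ in terms of $R$. Both ranges in (2·8) are $\gg X^{1/2}Y^{-11}$. Hence the number of pairs $(P,R)$ is
$$\ll\frac{Xv}{Kaa'}.\tag{2·11}$$

Let $\Delta$ be the product of the fifteen pairwise determinants of the linear forms $P,R,\Lambda_1,\Lambda_2,\Lambda_1',\Lambda_2'$. We have $\det(\Lambda_1,\Lambda_2)=-c_0n_0b^2$, so $bb'\mid\Delta$. For our quadruples, only the four determinants $\det(\Lambda_i,\Lambda_j')$ can vanish. Each of these has degree exactly one in $t$. We also see from (2·7) that, for $p\nmid K$, the reduction of $\Delta$ modulo $p$ is a nonzero polynomial of bounded degree in $s,t,s',t'$.

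Call the quadruple *exceptional* if $v>Y^{1/10}$ or $\Delta=0$. We claim that the sum of $v$ over the exceptional quadruples is $\ll aa'Y^{-1/20}$. There are three cases.

Suppose first that $v\le Y^{1/10}$ and $\Delta=0$. The other variables leave at most four values of $t$, so the sum is $\ll aa'Y^{1/10}/T$.

Suppose next that $v>Y^{1/10}$ and $\Delta_1\ne0$. Given $t,t'$, relation (2·10) leaves $X^{o(1)}$ values of $v$. Since $(t,b)=(t',b')=1$, both $s$ and $s'$ are then determined modulo $v$. The sum is at most
$$X^{o(1)}\,TT'\max_{Y^{1/10}<v\le Y^{10}}v\Big(\frac Sv+1\Big)\Big(\frac{S'}v+1\Big)\ll X^{o(1)}aa'Y^{-1/10}.$$

Suppose finally that $v>Y^{1/10}$ and $\Delta_1=0$. As $t,t'$ are squarefree, we have $t=t'$ and $n_0=n_0'$. The reduced fractions $a/b$ and $a'/b'$ differ, since otherwise the two elements of $\mathcal R$ would coincide. Writing $b=v\beta$ and $b'=v\beta'$, we get
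$$t\mid a\beta'-a'\beta\ne0,\qquad v\beta\equiv a\pmod t.$$
In a dyadic range $v\asymp B$, there are $\ll aa'/B^2$ choices of $(\beta,\beta')$, then $X^{o(1)}$ choices of $t$, then $\ll B/T+1$ choices of $v$. The sum over this range is $\ll X^{o(1)}aa'(1/T+1/B)$.

This proves the claim. By (2·11), the exceptional quadruples are negligible in (2·9).

For any other quadruple, apply Lemma 2.3 to $(P,R)$ in each permitted class modulo $[b,b']$, using the primes $p\nmid\Delta$. The local weight is $0$ if $p\mid PR$, and it has a factor $\frac13$ for each of $\Lambda_1,\Lambda_2,\Lambda_1',\Lambda_2'$ divisible by $p$. Its mean is $1-14/(3p)+O(p^{-2})$. Hence
$$\sum_{P,R}\varrho(dm)\,\varrho(d'm')\ll\frac{Xv}{Kaa'}\,\frac{\psi(\Delta)^5}{L^{14/3}}.$$
Thus (2·9) will follow from
$$\sum_{s,t,s',t'}v\,\psi(\Delta)^5\varrho(b)\varrho(b')\ll aa'\,\psi(K)^CL^{-4/3},\tag{2·12}$$
where the sum is over non-exceptional quadruples.

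Since $0<|\Delta|\le X^{O(1)}$, the divisor bound gives
$$\psi(\Delta)^5\ll\sum_{j\mid\Delta,\ j\le Y^{1/10}}\frac{\mu(j)^2\,31^{\omega(j)}}j.$$
Fix $v,j\le Y^{1/10}$ with $(v,K)=1$. The conditions $v\mid b$, $v\mid b'$ and $v\mid\Delta_1$ determine $t,s,s'$ modulo $v$ from $t'$. They therefore have density at most $v^{-3}$. The condition $j\mid\Delta$ has density at most $C_1^{\omega(j)}(j,K)/j$. The joint density is at most the smaller of these, and hence at most
$$v^{-9/4}\big\{C_1^{\omega(j)}(j,K)/j\big\}^{1/4}.$$
In each class modulo $vj$, Lemma 2.3 bounds the mean of $\varrho(a-st)\varrho(a'-s't')$ by $O(\psi(vjK)^2L^{-4/3})$. So the left side of (2·12) is
$$\ll\frac{aa'\psi(K)^2}{L^{4/3}}\sum_v\frac{\psi(v)^2}{v^{5/4}}\sum_j\frac{\mu(j)^2C_2^{\omega(j)}(j,K)^{1/4}}{j^{5/4}}\ll\frac{aa'\psi(K)^C}{L^{4/3}},$$
as required. ∎

**Proof of Theorem 1.2.** The set $\mathcal R$ and the product $\Pi$ are invariant under the two involutions
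$$(a,b,c,d,t)\mapsto(b,a,d,c,-t),\qquad(c,d,m,n)\mapsto(d,c,n,m).$$
These permute $y_1,\dots,y_4$ transitively, so each $y_i$ has the same weighted distribution $\nu$.

Fix a sign, and let $\mathcal E$ be the set of $y\le X$ for which $\varepsilon(\ell y)$ has that sign. Four signs with product $-1$ include both signs. So every element of $\mathcal R^-$ has some $y_i\in\mathcal E$. By Lemmas 2.4 and 2.5,
$$XL^{-2}\ll\sum_{y\in\mathcal E}\nu(y)\ll\big(|\mathcal E|\,XL^{-4}\big)^{1/2}.$$
Hence $|\mathcal E|\gg X$. Replacing $X$ by $X/\ell$ gives the theorem. ∎

**Proof of Theorem 1.3.** Choose $\beta$ with $\varepsilon_\ell(2^{-1}\beta^2)=-1$. For $x\equiv\beta$ and $y\equiv0\pmod\ell$, consider
$$p_1=x,\qquad p_2=x+y,\qquad p_3=x+2y,\qquad p_4=\tfrac12(\ell-1)x+\ell y.$$
These forms are pairwise non-proportional, and there is no local obstruction to their being prime. Modulo $\ell$ they are units. Modulo $2$ and $3$ we may take $(x,y)\equiv(1,0)$, because $\ell\equiv11\pmod{12}$. Modulo any other prime, four lines do not cover the plane.

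The theorem of Green and Tao for systems of complexity at most two [8, Corollary 1.7] now gives $\gg N^2/(\log N)^4$ such pairs $(x,y)\in[N,2N]^2$ for which all four values are prime. For these pairs,
$$\ell p_2\equiv p_4\ (p_1),\qquad p_1\equiv-p_3\ (p_2),\qquad p_2\equiv-p_4\ (p_3),\qquad\ell p_3\equiv p_1\ (p_4).$$
The local factors at the $p_i$ therefore occur in equal pairs, and
$$\varepsilon(\ell p_1p_2)\,\varepsilon(\ell p_2p_3)\,\varepsilon(\ell p_3p_4)\,\varepsilon(p_4p_1)=\varepsilon_\ell(\beta^2)^2\,\varepsilon_\ell(-2^{-1}\beta^2)=-1.$$
So both signs occur among these four moduli. Each modulus is $O_\ell(N^2)$ and arises from $O(1)$ pairs $(x,y)$. Taking $N$ to be a small multiple of $\sqrt X$ gives the result. ∎
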